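\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\OPT}{\mathrm{OPT}}
\allowdisplaybreaks

\title{Online metric allocation without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the metric allocation problem of Bansal and Coester, an online algorithm moves a divisible resource around an $n$-point metric space. Each request charges a cost that depends on the amount held at one point. For convex costs on weighted stars they obtained an $O(\log n)$ competitive ratio. For non-convex monotone costs they proved a deterministic lower bound of $\Omega(n)$, and their upper bounds on general metrics were $O(n^2)$ deterministically and $O(n\log n)$ with randomization.

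\smallskip
We show that randomized algorithms do not need convexity. On every metric there is a $\mathrm{polylog}(n)$-competitive algorithm for arbitrary \emph{unimodal} costs, and on weighted stars the ratio is $\Theta(\log n)$. The general bound also holds for $k$ indivisible servers, independently of $k$. The main idea is a rounding scheme, based on tokens that split as they descend a tree, whose loss does not multiply across the levels of the tree.

\smallskip
We also settle the order of the deterministic ratio for non-increasing costs, by giving a $(2n-1)$-competitive algorithm on every metric.
\end{abstract}

\section{Introduction}

In the online \emph{metric allocation} problem (MAP) of Bansal and Coester~\cite{BC21}, one unit of a resource is spread over a metric space $(M,d)$ with $n\ge2$ points. Its placement is a vector in $\Delta=\{x\in\R_+^M:\sum_i x_i=1\}$. In step $t$, each point $i$ reveals a function $c_{t,i}\colon[0,1]\to[0,\infty]$. The algorithm then chooses $x(t)\in\Delta$. It pays the \emph{movement cost} of transporting $x(t-1)$ to $x(t)$ and the \emph{service cost} $\sum_i c_{t,i}(x_i(t))$.

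Convex costs model diminishing returns, but many tasks behave differently. A job may need a crew of a given size and be lost if one worker is missing. We assume only that each cost function $c$ is \emph{unimodal}: every sublevel set $\{s:c(s)\le a\}$ is a closed interval, possibly empty. This covers all lower semicontinuous functions that are monotone or convex. The resulting problem contains several familiar ones.
\begin{itemize}
\item \textbf{Metrical task systems and $\boldsymbol k$-server.} Linear costs give randomized metrical task systems (MTS). The constraints $x_i\ge1/k$ give fractional $k$-server.
\item \textbf{The allocation problem.} Cot\'e, Meyerson and Poplawski~\cite{CMP08} considered $k$ indivisible servers on a uniform metric, where a request costs an arbitrary non-increasing function of the number of servers present. Polylogarithmic ratios were later obtained for convex costs~\cite{BBN10} and for a fractional relaxation~\cite{BBMN15}. That relaxation suffices for $k$-server, but it has an $\Omega(k)$ integrality gap for the allocation problem itself.
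\item \textbf{Function chasing.} Our problem is to chase sums of one-dimensional quasiconvex functions on the simplex, in a transportation norm. Some restriction on the summands is necessary. Arbitrary costs on two points encode MTS on any finite subset of an interval, so they admit no finite ratio~\cite{BCR23}.
\end{itemize}

\subsection{Understanding non-convex costs}

\paragraph{Example.} Suppose each request charges a small penalty at one point unless that point holds at least $1/(n-1)$. Some point must go short. With convex costs one would hedge by taking a little from everybody. Here this incurs every penalty, while the optimum sacrifices only the least requested point. This is the $\Omega(n)$ lower bound of~\cite{BC21}. A randomized algorithm can instead put the whole shortage, a \emph{hole}, at one random point.

\paragraph{The difficulty due to holes of many sizes.} In general, choosing the holes is a knapsack problem. On a star, the related generalized caching problem is solved by rounding with knapsack cover inequalities~\cite{BBN12,ACER12}, which loses a constant factor. Losing a constant factor at each of $\log n$ levels of a tree gives only a polynomial bound.

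Rounding just once, at the leaves, fails for a different reason. Inside a small cluster the optimum can cheaply turn one deep hole into many shallow ones, and back. If the rounded total of the cluster reacts to these changes, the algorithm moves resource over long distances.

\subsection{Results and techniques}

Our main result is the following. All randomized bounds are against an oblivious adversary.

\begin{theorem}\label{thm:main}
On every $n$-point metric there is an $O(\log^{16}n)$-competitive randomized algorithm for MAP with unimodal costs. On ultrametrics the ratio is $O(\log^{15}n)$.
\end{theorem}

The previous bound, for non-increasing costs, was $O(n\log n)$~\cite{BC21}. We do not determine the right exponent: the lower bound inherited from MTS is $\Omega(\log^2n)$ on some metrics and $\Omega(\log n)$ on every metric~\cite{BCR23}. On weighted stars we match the latter, so the bound of~\cite{BC21} for convex costs survives without convexity.

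\begin{theorem}\label{thm:star}
On weighted stars there is an $O(\log n)$-competitive randomized algorithm for MAP with unimodal costs.
\end{theorem}

Both theorems use a minimax argument, and we make no claim about running time.

\begin{corollary}\label{cor}
On every $n$-point metric, the ratio $O(\log^{16}n)$ is achieved
\textup{(a)} by a randomized algorithm for any number $k$ of indivisible servers with unimodal costs on $\{0,\dots,k\}$, and
\textup{(b)} by a deterministic algorithm for MAP with lower semicontinuous convex costs.
\end{corollary}

Part (a) covers the integral allocation problem, though without the $(1+\epsilon)$-competitive service cost sought in~\cite{CMP08}. Part (b) gives the polylogarithmic ratio for convex costs that Bansal and Coester asked for.

\paragraph{Many shallow holes.} We fix a distribution over inputs and imitate the posterior distribution of the optimum. Each point is first given a fairly generous amount. To pay for this, we sample the posterior's holes many times, each at a small fraction of its depth. The totals then concentrate, and the rare failures can be repaired cheaply.

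\paragraph{Splitting tokens.} On a tree, a hole is ordered by an internal node and carried to the leaves by a token that repeatedly splits in half. The splitting rule is derived from nested random windows over the optimum's hole. It conserves mass exactly, and it sends few separate tokens to any one leaf.

\paragraph{Deterministic algorithms.} A different and short argument closes the gap between $\Omega(n)$ and $O(n^2)$ left in~\cite{BC21}.

\begin{theorem}\label{thm:det}
On every $n$-point metric there is a deterministic $(2n-1)$-competitive algorithm for MAP with non-increasing lower semicontinuous costs.
\end{theorem}

\subsection{Other related work}

The closest work in technique is OpenAI's $O(\log^2k)$ bound for randomized $k$-server~\cite{Ope26}. It combines minimax with the posterior of a hidden optimum, and it gives each subtree a lazily tracked lower-tail statistic with a slowly varying parameter. Our levels in Section~\ref{sec:levels} follow the same plan. That work enforces hard unit demands, so it does not meet the knapsack structure above. Posterior matching is developed for other online problems by Kesselheim, Molinaro, Patton and Singla~\cite{KMPS26}. We use no theorem from either paper.

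Heavy paths were used in~\cite{BBMN15} to remove the dependence on the aspect ratio, and they play the same role here. Theorem~\ref{thm:det} combines the electrical networks of Coppersmith, Doyle, Raghavan and Snir~\cite{CDRS93} with the least action principle for sandpiles~\cite{FLP10}. For non-separable costs, even convex ones, chasing has a linear lower bound in every norm~\cite{Chr26}.

\subsection{Organization}

Section~\ref{sec:prelim} sets up the distributional model. Section~\ref{sec:star} develops the sampling and repair steps and proves Theorem~\ref{thm:star}. Section~\ref{sec:general} adds the tokens and proves Theorem~\ref{thm:main}. Section~\ref{sec:det}, which can be read on its own, proves Theorem~\ref{thm:det}. The minimax step and Corollary~\ref{cor} are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

Write $[a]_+=\max\{a,0\}$ and $a\vee b=\max\{a,b\}$. For a vector $f$ with sum zero, $\norm f$ is the cost of transporting its negative part to its positive part. A weighted star has $d(i,j)=w_i+w_j$, and there $\norm f=\sum_iw_i|f_i|$.

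\paragraph{Known input distributions.} By Appendix~\ref{app:minimax}, it suffices to be competitive in expectation against a known, finitely supported distribution over inputs of equal length and finite optimum. For each input fix an optimal solution $y$, with $y(0)=x(0)$.

A \emph{hidden} process, such as $y$, may depend on the whole input but has a fixed initial value. It is \emph{observable} if its value at time $t$ depends only on the first $t$ steps. The algorithm tosses all its coins at the start, independently of the input. We write $\P_t$ and $\E_t$ for conditioning on the first $t$ steps of the input, so these still average over the coins. We usually omit the argument $t$. The expected variation of a process $f$ is $V(f)=\E\sum_t|f(t)-f(t-1)|$.

Call an algorithm \emph{$\alpha$-dominated} if for all $t$, $i$ and $s$,
\begin{equation}\label{eq:dom}
\P_t(x_i<s)\le\alpha\,\P_t(y_i<s)\qquad\text{and}\qquad\P_t(x_i>s)\le\alpha\,\P_t(y_i>s).
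\end{equation}
A unimodal cost satisfies $c(s)=\int_0^\infty\1_{c(s)>a}\,da$, and each integrand is the indicator of the complement of a closed interval. So the expected service cost of an $\alpha$-dominated algorithm is at most $\alpha$ times that of $y$.

\paragraph{Lazy tracking.} Posterior statistics can fluctuate even when $y$ stands still. Some tolerance removes this effect.

\begin{lemma}\label{lem:track}
Let $Y$ be a real hidden process.
\begin{enumerate}
\item[(a)] Let $0<r<r'<1$ and $Q(0)=Y(0)$. Let $Q(t)$ be the point nearest to $Q(t-1)$ in the compact interval $\{s:\P_t(Y\le s)\ge r,\ \P_t(Y<s)\le r'\}$. Then $V(Q)\le2V(Y)/(r'-r)$.
\item[(b)] If $0\le Y\le1$ and $0<\epsilon,\delta\le1/4$, there is an observable $\mu$ with $\E_tY+\delta\le\mu\le(1+\epsilon)(\E_tY+\delta)$ and $V(\mu)=O(\epsilon^{-1}\log(1/\delta))V(Y)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $\bar r=(r+r')/2$ and $\phi(s,Y)=(1-\bar r)[s-Y]_++\bar r[Y-s]_+$. The potential $\phi(Q,Y)$ is nonnegative, initially zero, and $1$-Lipschitz in $Y$. The slope of $\E_t\phi(s,Y)$ in $s$ is $\P_t(Y<s)-\bar r$ almost everywhere. Moving towards the interval therefore decreases it at rate at least $(r'-r)/2$. Take expectations and sum over $t$.

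(b) Let $N=(1+\epsilon/2)(Y+\delta)$. Start at $\mu=N(0)$ and again move to the nearest allowed point. Use $\phi=\mu-N-N\ln(\mu/N)\ge0$. Outside the allowed interval, the slope $1-\E_tN/\mu$ has magnitude at least $\epsilon/4$ and the right sign. Since $\mu,N\in[\delta,2]$, the potential is $O(\log(1/\delta))$-Lipschitz in $Y$.
\end{proof}

We call $Q$ the \emph{$(r,r')$-quantile} of $Y$. By induction on $t$, it is non-decreasing in $r$ and in $r'$.

\section{A first algorithm for weighted stars}\label{sec:star}

\subsection{Overview}

Consider the first inequality in~\eqref{eq:dom}. If $x_i$ is at least the posterior $\beta$-quantile of $y_i$, it holds with $\alpha=1/\beta$. But these quantiles may sum to more than $1$. We will choose slightly larger \emph{levels} whose excess is covered by a constant times the expected rare holes. We then dig the average of $K$ sampled holes, scaled by a constant. The expected volume dug, and with it the movement, does not grow with $K$. Only the service cost does, and $K=O(\log n)$ suffices on stars.

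We present the construction on an arbitrary tree, since Section~\ref{sec:general} needs it too. To get the second inequality in~\eqref{eq:dom} we also apply it to $-y$. This is legitimate because, until the two sides are combined, we never use the sign of $y$.

\subsection{Levels and holes}\label{sec:levels}

\paragraph{Trees.} Let $T$ be a rooted tree with at most $4n$ nodes. Write $p(v)$ for the parent of $v$ and $T_v$ for its subtree. One child of each internal node is \emph{heavy} and the others are \emph{light}. The light leaves are the points of $M$. The heavy leaves are \emph{dummies}, on which $y=0$. Vectors on leaves extend to all nodes by subtree sums.

A \emph{heavy path} starts at its \emph{top}, which is the root or a light node, and follows heavy children to a leaf. For $a$ strictly above $v$ on one heavy path, let $\cB(a,v)$ be the set of light children of the nodes from $a$ down to $p(v)$. Thus $y_a=y_v+\sum_{b\in\cB(a,v)}y_b$.

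Nodes have weights $w_v\ge0$, which are zero at leaves. Assume that every downward path from $v$ has total weight at most $Bw_v$, and that every root-to-leaf path has at most $D$ light nodes. Set $|f|_T=\sum_{v\ne\mathrm{root}}w_{p(v)}|f_v|$ and $V_T(f)=\sum_{v\ne\mathrm{root}}w_{p(v)}V(f_v)$.

\begin{lemma}\label{lem:prop}
If $f_{\mathrm{root}}=0$ and $\sum_{p(v')=v}|f_{v'}|\le|f_v|+e_v$ with $e_v\ge0$ for all internal $v$, then $|f|_T\le B\sum_vw_ve_v$.
\end{lemma}
\begin{proof}
Let $W_v$ be the largest weight of a downward path from $v$. Multiply the inequality at $v$ by $W_v$, use $W_v\ge w_v+W_{v'}$ on the left, and sum over $v$. The terms $W_v|f_v|$ cancel.
\end{proof}

Fix the parameters
\[
\epsilon=\frac1{4D},\qquad\beta=\frac{2^{-16}}D,\qquad\gamma=\frac{\epsilon\beta}{16},\qquad\delta_0=\frac\gamma{128n},\qquad\rho=\frac\delta{16n}.
\]
The number $\delta\le\delta_0$ and an integer $K$ will be chosen later.

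\paragraph{Floors and ceilings.} Let $N_v$ be the number of nodes of $T_v$. The \emph{floor} $F_v$ is the $((N_v-\frac12)\rho,N_v\rho)$-quantile of $y_v$. The \emph{ceiling} $C_v$ is its $(0.4,0.6)$-quantile. Then $\P_t(y_v<F_v)\le\delta/4$. By a union bound, $y_v$ is below the sum of its children's floors with probability at most $(N_v-1)\rho$. Hence $F_v\ge\sum_{p(v')=v}F_{v'}$. We call a family with this property \emph{superadditive}.

\paragraph{Levels.} For a light node $b$, let $\lambda_b=\frac14(1+2\epsilon)^{-k}\in[\frac18,\frac14]$, where $k$ counts the light nodes from the root down to and including $b$. Let $Q_b(r)$ be the $(r,(1+\epsilon)r)$-quantile of $y_b$. Define the \emph{level} and the hidden \emph{shortfall} by
\[
u_b=\int_0^1Q_b\bigl(\lambda_b(r\vee\beta)\bigr)\,dr,\qquad z_b=[Q_b(\lambda_b\beta)-y_b]_+.
\]
Monotonicity and Lemma~\ref{lem:track} give
\begin{equation}\label{eq:levels}
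F_b\le Q_b(\lambda_b\beta)\le u_b\le C_b,\qquad\P_t(z_b>0)\le\beta,\qquad V(u_b)+V(z_b)=O(D^2)V(y_b).
\end{equation}
Put $u_{\mathrm{root}}=y_{\mathrm{root}}$. Each heavy child receives what remains of its parent's level, so that $u$ is additive. These remainders may be negative.

\paragraph{Holes.} Each light node $b$ will produce random numbers $X_{b,1},\dots,X_{b,K}\ge0$. Under $\P_t$ all these numbers are independent, and
\begin{equation}\label{eq:samples}
\P_t(4X_{b,k}>s)\ge\P_t(z_b>s)-2\delta_0\qquad\text{for all }s>0.
\end{equation}
The node orders a hole of size $H_b=\frac{128}K\sum_kX_{b,k}$. These holes pay for the excess of the levels.

\begin{lemma}\label{lem:supply}
Let $a$ be strictly above $v$ on a heavy path. Let $U=C_a$, or let $a$ be the top and $U=u_a$. With probability at least $1-e^{-K\gamma/128}$ under $\P_t$,
\[
F_v+\sum_{b\in\cB(a,v)}(u_b-H_b)\le U.
\]
\end{lemma}
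\begin{proof}
All sums over $b$ range over $\cB(a,v)$. Let $\xi=F_v+\sum_bu_b-U$, and assume $\xi>0$. Put $z=\sum_bz_b$ and $\tau=\xi/\gamma$. We first prove an analogue of a knapsack cover inequality:
\begin{equation}\label{eq:cover}
\E_t\min\{1,z/\tau\}\ge\gamma/8.
\end{equation}
This is clear if $\P_t(z>\tau)\ge\gamma$. Otherwise the event $G=\{z\le\tau,\ y_v\ge F_v\}$ has probability at least $1-2\gamma$.

All the nodes $b$ share one value $\lambda=\lambda_b$. Let $q(r)=\min\{s:\P_t(y_a\le s)\ge r\}$. Enlarging the probability space, write $y_a=q(\Theta)$ with $\Theta$ uniform on $(0,1)$. Choose $\theta_0$ so that $A=G\cap\{\Theta\le\theta_0\}$ has probability $(1+\epsilon)\lambda$. Given $A$, we have $\Theta\le(1+\epsilon)\lambda r+2\gamma$ with probability at least $r$. Since $2\gamma\le\epsilon\lambda\beta$,
\[
\E_t[y_a\mid A]\le\int_0^1q\bigl((1+2\epsilon)\lambda(r\vee\beta)\bigr)\,dr\le U.
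\]
The last step uses $(1+2\epsilon)\lambda\le\frac14$ if $U=C_a$, and $(1+2\epsilon)\lambda=\lambda_a$ if $a$ is light and $U=u_a$. It is trivial at the root.

On the other hand, $y_b+z_b=y_b\vee Q_b(\lambda\beta)$. Given $A$, this is below $Q_b(\lambda(r\vee\beta))$ with probability at most $r$, for every $r$. So $\E_t[y_b+z_b\mid A]\ge u_b$. Summing over $b$ and using $y_v\ge F_v$ on $A$, we get $\xi\le\E_t[z\mid A]\le8\,\E_t[z\1_G]$. This proves~\eqref{eq:cover}.

Now consider the independent variables $\min\{1,4X_{b,k}/\tau\}$. By~\eqref{eq:samples}, \eqref{eq:cover} and subadditivity of $\min\{1,\cdot\}$, their sum has mean at least $K(\gamma/8-8n\delta_0)=K\gamma/16$. By the Chernoff bound, the sum is at least $K\gamma/32$ with the stated probability. In that case $\sum_bH_b\ge\frac{128}K\cdot\frac\tau4\cdot\frac{K\gamma}{32}=\xi$.
\end{proof}

\subsection{Repairing a proposal}

A \emph{proposal} for $y$ is a real vector $\hat x$ on the leaves, computed online, with $\hat x_{\mathrm{root}}=y_{\mathrm{root}}$ and $\hat x_b\le u_b-H_b$ for all light $b$. It \emph{succeeds} at a given time if
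\begin{enumerate}
\item[(S1)] $\hat x_v\ge F_v$ for every node $v$, and
\item[(S2)] $C_a-\sum_{b\in\cB(a,v)}\hat x_b\ge F_v$ whenever $a$ is strictly above $v$ on a heavy path.
\end{enumerate}
We take $K$ to be a large constant times $\gamma^{-1}\log(1/\rho)$. Then all $O(n^2)$ inequalities of Lemma~\ref{lem:supply}, and hence (S2), hold except with probability $\rho/2$.

\begin{lemma}\label{lem:repair}
Let $\alpha,\alpha'\ge1$. Suppose $y$ has a proposal which at every time fails with $\P_t$-probability at most $\rho$, and which satisfies
\[
\P_t(\hat x_i<s)\le\alpha\,\P_t(y_i<s)+\rho\quad(i\in M,\ s\in\R),\qquad\sum_{b\text{ light}}w_{p(b)}V(\hat x_b)\le\alpha'V_T(y).
\]
Suppose the same holds for $-y$. Then there is an $(\alpha+4)$-dominated algorithm with $V_T(x)=O(B^2\alpha')V_T(y)$.
\end{lemma}
\begin{proof}
\emph{Lower bounds.} We define a superadditive family $\ell$ with $F\le\ell\le C$ from the top down, starting with $\ell_{\mathrm{root}}=y_{\mathrm{root}}$. At a node $v$, first give every child its floor. Then use the rest of $\ell_v$ to raise the children in a fixed order, heavy child last, for as long as it lasts. A light child $b$ is raised to $\hat x_b\vee F_b$, and the heavy child $v^+$ is raised to $C_{v^+}$.

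We claim that if the proposal succeeds, then at every internal node $v$ the light children $b$ and the heavy child receive
\begin{equation}\label{eq:success}
\ell_b=\hat x_b,\qquad\ell_{v^+}=\min\Bigl\{C_{v^+},\ \ell_v-\sum_b\hat x_b\Bigr\}.
\end{equation}
Suppose this holds above $v$. Then $\ell_v-\sum_b\hat x_b$ equals either $\hat x_{v^+}$ or one of the numbers $C_a-\sum_{b\in\cB(a,v^+)}\hat x_b$. By (S1) and (S2) it is at least $F_{v^+}$, so every light child is raised in full.

Let primes denote values at the previous time. The children's values are non-decreasing in $\ell_v$, and their sum is $1$-Lipschitz in $\ell_v$. In the $\ell_1$ norm they are $O(1)$-Lipschitz in every other input. So Lemma~\ref{lem:prop} applies to $\ell-\ell'$, with $e_v$ a constant times the total change of the children's inputs $\hat x_b$, $C$ and $F$. By~\eqref{eq:success}, the changes of $F$ can be left out unless the proposal fails at one of the two times. Given the input, this has probability at most $2\rho$, and $F$ does not depend on the coins. Since $V(F_v)\le4V(y_v)/\rho$ and $V(C_v)\le10V(y_v)$, we obtain $V_T(\ell)=O(B\alpha')V_T(y)$.

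If $s\le F_i$, then $\ell_i<s$ is impossible. If $s>F_i$, then $\P_t(y_i<s)\ge\rho/2$. In both cases $\P_t(\ell_i<s)\le(\alpha+4)\P_t(y_i<s)$.

\emph{Combining the two sides.} The ceilings of $-y$ are $-C$. Apply the construction to $-y$ and negate the result. This gives a subadditive family $h\ge C\ge\ell$ with the symmetric guarantees.

We maintain an additive $x$ with $\ell\le x\le h$, again from the top down. Given the new $x_v$, project each child's old value onto its new interval. Then move the children in a common direction within their intervals until they sum to $x_v$. Superadditivity of $\ell$ and subadditivity of $h$ make this possible. The children move in total by at most $|x_v-x'_v|$ plus twice the movement of their interval endpoints. Lemma~\ref{lem:prop} gives the bound on $V_T(x)$.

Finally, $\ell=h=0$ at dummies and $x_i\ge F_i\ge0$ for $i\in M$, so $x\in\Delta$. At time $0$ we have $\ell=h=y(0)$.
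\end{proof}

\subsection{The algorithm on stars}

\begin{proof}[Proof of Theorem~\ref{thm:star}]
Round the weights up to powers of two. Take a heavy path with one node for each weight that occurs, in decreasing order, followed by a dummy. Attach each point as a light child of the node with its weight. Then $B=2$ and $D=1$. By a geometric sum, $|f|_T=\Theta(\norm f)$ for vectors $f$ on $M$ with sum zero. Let $\delta=\delta_0$, so that $K=\Theta(\log n)$.

Draw independent uniform $\theta_{i,k}\in[0,1]$. Put $r_{i,k}=(\theta_{i,k}/2)\vee\delta_0$ and
\[
X_{i,k}=[Q_i(\lambda_i\beta)-Q_i(r_{i,k})]_+,\qquad\hat x_i=u_i-H_i.
\]
The dummy receives the remainder. If $P=\P_t(z_i>s)$ exceeds both $2\delta_0$ and $\theta_{i,k}$, then $(1+\epsilon)r_{i,k}<P$, which forces $X_{i,k}>s$. This gives~\eqref{eq:samples}.

We have $X_{i,k}>0$ only if $\theta_{i,k}<\beta$. So, except with probability $ne^{-\Omega(K)}\le\rho/2$, every point has at most $K/128$ nonzero samples. Then $H_i\le\max_kX_{i,k}$, and
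\[
\hat x_i\ge Q_i\bigl(\min\{\lambda_i\beta,r_{i,1},\dots,r_{i,K}\}\bigr)\ge F_i.
\]
This is (S1) at the points. At heavy nodes, (S1) is Lemma~\ref{lem:supply} with $a$ the root. Moreover, $Q_i(r)<s$ implies $r\le\P_t(y_i<s)$, so we may take $\alpha=2K+8/\beta$.

By Lemma~\ref{lem:track}, $V(X_{i,k})=O(1+\E[1/r_{i,k}])V(y_i)=O(\log n)V(y_i)$. Hence $\alpha'=O(\log n)$, and Lemma~\ref{lem:repair} completes the proof.
\end{proof}

\section{General metrics}\label{sec:general}

Every $n$-point metric is dominated by a random ultrametric that stretches each distance by $O(\log n)$ in expectation~\cite{FRT04}. So it suffices to prove the second statement of Theorem~\ref{thm:main}.

Round the distances of the ultrametric up to powers of two. Represent it by a tree in which the distance between two leaves is the weight of their lowest common ancestor, and weights at least halve along each edge. Replace each internal node by a balanced binary tree of nodes of the same weight. Replace each point by a node of weight zero whose children are that point and a dummy. In the resulting tree $T$, let the heavy child be one with the most leaves, preferring the dummy.

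Put $L=\lceil\log_2n\rceil+2$. We may take $B=2L$ and $D=L$. For vectors $f$ on the leaves with sum zero,
\begin{equation}\label{eq:norms}
\norm f\le|f|_T\le4L\norm f.
\end{equation}

What is new is that a hole ordered by $b$ has to be dug at the leaves of $T_b$. We first describe how a known hole can be divided among tokens. The algorithm will imitate the posterior of this division.

\subsection{Routes from nested windows}

A \emph{route} from a light node $b$ is a sequence of steps. Its current node is initially $b$. A step chooses a node $v$ on the heavy path at or below the current node. It either \emph{turns} at $v$, making the light child of $v$ current, or \emph{halts} at $v$, making $v$ current. A route is \emph{complete}, and ends, when it halts at a leaf. An $L$-th halt must be at a leaf. Thus routes have fewer than $2L$ steps.

Let $g(\sigma)$ be the number of halts of a route $\sigma$. Let $w(\sigma)=w_v$ if its last step is at $v$, and let $w(\emptyset)=w_{p(b)}$. An incomplete route has at most $8n$ one-step \emph{extensions}. We order them from the top of the heavy path downwards, breaking ties in a fixed way.

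Let $\pi$ be a probability vector on the leaves of $T_b$. Give $b$ the interval $I_b=[0,1)$. Recursively divide $I_v$ into half-open intervals for the two children, of lengths given by $\pi$, with the light child on the left. Let $U_0=0$, and obtain $U_{k+1}$ by adding to $U_k$ an independent uniform number in $[0,2^{-k-1}]$. The \emph{windows} $W_k=[U_k,U_k+2^{-k})$ are nested, and $U_k$ has density at most $2$ for $k\ge1$.

For $1\le k<L$, let $v_k$ be the lowest node whose interval contains $W_k$. Let $v_L$ be the leaf whose interval contains $U_L$. Consider the random route that halts at $v_1,v_2,\dots$ until it is complete. It always ends at $v_L$. Let $\Lambda_\sigma(\pi)$ be the probability that it begins with $\sigma$.

\begin{lemma}\label{lem:windows}
The following hold, where $\omega$ ranges over complete routes.
\begin{enumerate}
\item[(a)] Let $\sigma$ be empty, or end with a halt at an internal node. The sum of $\Lambda_\omega(\pi)$ over all $\omega$ that begin with $\sigma$ and end in $T_v$ is at most $2^{g(\sigma)+1}\pi_v\Lambda_\sigma(\pi)$.
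\item[(b)] The sum of $2^{g(\omega)}\Lambda_\omega(\pi)$ over all $\omega$ that end at a given leaf is at most $8L$.
\item[(c)] $\sum_\sigma w(\sigma)|\Lambda_\sigma(\pi)-\Lambda_\sigma(\pi')|=O(L^3)\norm{\pi-\pi'}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Let $k=g(\sigma)<L$. Whether the route begins with $\sigma$ is determined by $U_0,\dots,U_k$. Given these, $U_L$ has density at most $2^{k+1}$.

(b) If the route ends at $i$ with $k\ge2$ halts, then $W_{k-1}$ meets $I_i$ without lying inside it. So it contains an endpoint of $I_i$, which has probability at most $8\cdot2^{-k}$. This bound is trivial for $k=1$. Sum over $k$.

(c) By decomposing an optimal transport, we may assume that $\pi'$ is obtained by moving mass $\xi$ from a leaf $i$ to a leaf $i'$. Let $a$ be their lowest common ancestor. Only intervals of nodes strictly below $a$ change. So $\Lambda_\sigma$ is unchanged unless the last step of $\sigma$ is in $T_a$, in which case $w(\sigma)\le w_a$. Routes have fewer than $2L$ steps. It therefore suffices to couple the two random routes so that they differ with probability $O(L^2\xi)$.

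Cut a segment $E$ of length $\xi$ out of $I_i$ and reinsert it at $i'$. This defines a measure-preserving bijection $\varphi$ of $[0,1)$, which is a piecewise translation with at most three breakpoints. Outside $E$, it preserves order, preserves the leaf of each point, and moves points by at most $\xi$.

We try to maintain $U'_k=\varphi(U_k)$ and $U_k\notin E$ for all $k\ge1$. Suppose this has worked up to $k$, and let $J=[U_k,U_k+2^{-k-1}]$. The variable $\varphi(U_{k+1})$ is uniform on $\varphi(J)$, and $U'_{k+1}$ is uniform on $J'=[U'_k,U'_k+2^{-k-1}]$. Both $\varphi(J\setminus E)$ and $J'$ lie within distance $\xi$ of $J$, so their overlap has length at least $|J|-3\xi$. Thus the next step can be coupled except with probability $3\xi/|J|$. For $k\ge1$ it can be coupled perfectly unless $J$ contains a breakpoint, which has probability at most $6|J|$. Also $\P(U_{k+1}\in E)\le2\xi$. So the coupling breaks with total probability $O(L\xi)$.

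When it holds, $U_k$ and $U'_k$ lie at the same leaf. For $k<L$, the node $v_k$ is the lowest node $v$ at or above this leaf whose interval extends at least $2^{-k}$ beyond $U_k$. This extension changes only if $T_v$ contains $i$ or $i'$, and then by at most $\xi$. Such nodes have at most $2(L+1)$ distinct right endpoints, because a heavy child shares its right endpoint with its parent. For $v_k$ to change, $U_k+2^{-k}$ must be within $\xi$ of one of them. This has probability $O(L\xi)$ for each $k$.
\end{proof}

\subsection{Algorithm}

\paragraph{Hidden masses.} Put $Z_v=[u_v-y_v]_+$, so that $Z_b\ge z_b$ for light $b$. Fix a light node $b$ and an integer $j\le0$, called a \emph{class}. With $n_v$ the number of leaves of $T_v$, let
\[
\chi_j=\min\{1,[2^{-j}z_b-1]_+\},\qquad Z^j_v=[u_v-y_v-n_v2^{j-L}]_+.
\]
At an internal node, $Z^j_v$ is at most the sum of the values at the children.

Suppose $\chi_j>0$. Then $Z_b>2^j$, and $Z^j_b\ge Z_b/2$ because $2^L\ge4n$. Let $\pi^j$ be the law of the leaf reached by a walk from $b$ that enters each child with probability proportional to $Z^j$. By induction, $\pi^j_v\le Z^j_v/Z^j_b$. Hence
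\begin{equation}\label{eq:pi}
\pi^j_v\le2Z_v/Z_b\le2^{1-j}Z_v,\qquad\text{and}\qquad\pi^j_v>0\ \text{ implies }\ Z_v>2^{j-L}.
\end{equation}
From now on, each route carries its pair $(b,j)$ with it. Its \emph{hidden mass} is $A_\sigma=\chi_j\Lambda_\sigma(\pi^j)$, or zero if $\chi_j=0$. Write $\bar A_\sigma=\E_tA_\sigma$. The mass of an incomplete route is the sum of the masses of its extensions.

\paragraph{Capacities.} Let $\delta_s=\delta_0(48n)^{-s}$ and $\delta=\delta_{2L}/2$. Then $\log(1/\rho)=\Theta(L^2)$ and $K=\Theta(L^4)$. Let $\mu_\sigma$ track $A_\sigma$ as in Lemma~\ref{lem:track}(b). For a route with $s$ steps, define the \emph{capacity} $m_\sigma$ and the number $r_\sigma$ by
\[
m_\sigma=(1+\epsilon)^s[\mu_\sigma-2\delta_s]_+,\qquad r_\sigma=m_\sigma+\delta_s.
\]
Since $(1+\epsilon)^{2L}\le2$, we have $V(m_\sigma)=O(L^3)V(A_\sigma)$.

\begin{lemma}\label{lem:cap}
If $m_\sigma>0$, then $\bar A_\sigma\ge2\delta$, $m_\sigma\le4\bar A_\sigma$ and $r_\sigma\ge\bar A_\sigma/2$. If also $\sigma$ is incomplete, then $r_\sigma\le\sum_em_e$, summed over its extensions.
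\end{lemma}
\begin{proof}
We have $\mu_\sigma>2\delta_s\ge4\delta$, so $\mu_\sigma/2\le\bar A_\sigma\le\mu_\sigma$. Also $m_\sigma\le2\mu_\sigma$ and $r_\sigma\ge\mu_\sigma-\delta_s\ge\mu_\sigma/2$. For the last claim, use $\delta\le\delta_s/6$ and $8n\cdot2\delta_{s+1}=\delta_s/3$:
\[
r_\sigma\le(1+\epsilon)^s(\mu_\sigma-\delta_s)\le(1+\epsilon)^{s+1}\Bigl(\bar A_\sigma+\delta-\frac{\delta_s}2\Bigr)\le(1+\epsilon)^{s+1}\Bigl(\bar A_\sigma-\frac{\delta_s}3\Bigr)\le\sum_em_e.\qedhere
\]
\end{proof}

\paragraph{Tokens.} Each light node $b$ runs $K$ trials. Trial $k$ reads a uniform number $\theta\in[0,1)$ and finds the largest class $j$ whose empty route has capacity greater than $\theta$. If there is none, $X_{b,k}=0$. Otherwise $X_{b,k}=2^j$, and a token of size $128\cdot2^j/K$ is placed on that empty route.

A token on an empty route, or one that has just halted at an internal node, splits into two halves. Each half takes steps until it halts again. To take a step from $\sigma$, it reads a uniform $\theta'\in[0,1)$ and chooses the first extension $e$ with $\sum_{e'\le e}m_{e'}>\theta'r_\sigma$. By Lemma~\ref{lem:cap} such an $e$ exists, and it has positive capacity.

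There is an independent $\theta$ for each trial, and an independent $\theta'$ for each combination of trial, sequence of halves, and route. They are all drawn once. At every time the process is rerun with the same numbers and the current capacities.

It helps to view a trial's token as $2^L$ equal \emph{grains}, one for each sequence of $L$ choices of a half. A grain at $\sigma$ takes the extension $e$ with probability at most $m_e/r_\sigma$, and $m_e\le r_e$. So for a fixed grain, and $\omega$ beginning with $\sigma$,
\begin{equation}\label{eq:grain}
\P_t(\text{it reaches }\sigma)\le m_\sigma,\qquad\P_t(\text{it reaches }\omega\mid\text{it reaches }\sigma)\le\frac{m_\omega}{r_\sigma}\le\frac{8\bar A_\omega}{\bar A_\sigma}
\end{equation}
whenever $\omega\ne\sigma$ and $\sigma$ can be reached.

\paragraph{The proposal.} Start from $u$. For each token on a complete route from $b$, subtract its size at its leaf and add it at the dummy that ends the heavy path of $p(b)$. Call the result $\hat x$.

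Say that a complete route \emph{loads} $v$ if it starts at or above $v$ and ends in $T_v$. Let $Y_v$ be the total size of the tokens on such routes. For a light node $b$, and for a heavy node $v$ whose path has top $a$,
\begin{equation}\label{eq:proposal}
\hat x_b=u_b-Y_b\le u_b-H_b,\qquad\hat x_v=u_v-Y_v+\sum_{b'\in\cB(a,v)}H_{b'}.
\end{equation}
To check~\eqref{eq:samples} for $0<s<1$, choose $j$ with $2^{j+1}\le s<2^{j+2}$. The empty route of class $j$ has capacity at least $\E_t\chi_j-2\delta_0\ge\P_t(z_b>s)-2\delta_0$. If $\theta$ is below this capacity, then $4X_{b,k}>s$. For $s\ge1$ there is nothing to prove, since $z_b\le1$. So $\hat x$ is a proposal.

\subsection{Service cost analysis}

Fix a time. For a node $v$ and a number $R\ge0$, call a route $\omega$ that loads $v$ \emph{$(v,R)$-shallow} if $\E_t[A_\omega\1_{Z_v\le R}]\ge\bar A_\omega/2$. Although the tokens move independently, the shallow ones rarely pile up.

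\begin{lemma}\label{lem:load}
The total size $Y$ of the tokens on $(v,R)$-shallow routes satisfies $\P_t(Y>R)\le\rho/(8n)$.
\end{lemma}
\begin{proof}
Let $G=\{Z_v\le R\}$ and $\nu=2^{13}R/K$. We first show that any token that has just been created, or has just halted, contributes at most $\nu$ to $Y$ in expectation. Let it have class $j$ and $k$ halts, so that its size is $128\cdot2^{j-k}/K$.

Suppose it is on a shallow complete route $\omega$. Then $\bar A_\omega>0$, so some outcome in $G$ has $A_\omega>0$. In that outcome, either $k<L$ and a window of length $2^{-k}$ fits inside $I_v$, or $k=L$ and $\pi^j_v>0$. In both cases~\eqref{eq:pi} gives $2^{j-k}\le2R$, so the size is at most $\nu$. In particular $Y=0$ if $R=0$, and we may assume $R>0$.

Suppose it is on an incomplete route $\sigma$. By~\eqref{eq:grain}, Lemma~\ref{lem:windows}(a) and~\eqref{eq:pi}, its expected contribution is at most
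\[
\frac{128\cdot2^{j-k}}K\cdot\frac{16\,\E_t[\1_GA_\sigma2^{k+1}\pi^j_v]}{\bar A_\sigma}\le\nu.
\]

Next we bound the mean of $Y$. Use the first bound in~\eqref{eq:grain} and $m_\omega\le4\bar A_\omega$. The classes with $\chi_j>0$ have $\sum2^j\le2Z_b$. So the trials of one node $b$ contribute at most
\[
\sum_j128\cdot2^j\cdot8\,\E_t[\1_G\chi_j\,2\pi^j_v]\le2^{13}R\,\P_t(z_b>0)\le2^{13}\beta R.
\]
At most $L$ nodes $b$ load $v$, so $\E_tY\le R/8$.

Let $\zeta=1/(2L\nu)$. We claim that the contribution $Y'$ of a token with $k$ halts satisfies
\[
\E_te^{\zeta Y'}-1\le(1+1/L)^{L-k+1}\,\zeta\,\E_tY'.
\]
On a complete route this follows from $e^s-1\le s(1+s)$ for $s\in[0,1]$. Otherwise $Y'$ is a sum of two independent copies of a variable $Y''$. By downward induction on $k$, the number $f=\E_te^{\zeta Y''}-1$ is at most $(1+1/L)^{L-k}\zeta\,\E_tY''\le1/L$. The claim follows from $(1+f)^2-1\le2f(1+1/L)$.

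The trials are independent and $(1+1/L)^{L+1}\le4$. Hence $\E_te^{\zeta Y}\le e^{4\zeta\E_tY}\le e^{\zeta R/2}$. By Markov's inequality, $\P_t(Y>R)\le e^{-\zeta R/2}=e^{-\Omega(K/L)}\le\rho/(8n)$.
\end{proof}

\begin{lemma}\label{lem:service}
The proposal fails with probability at most $\rho$. Moreover, $\P_t(\hat x_i<s)\le O(L^7)\P_t(y_i<s)+\rho$ for all $i\in M$ and $s\in\R$.
\end{lemma}
\begin{proof}
For a node $v$, take $R=[u_v-F_v]_+$. Then $\P_t(Z_v>R)\le\P_t(y_v<F_v)\le\delta/4$. A route that can be reached has $\bar A_\omega\ge2\delta$, and $A_\omega\le1$. So every such route that loads $v$ is shallow. By Lemma~\ref{lem:load}, except with probability $\rho/2$ we have $Y_v\le[u_v-F_v]_+$ for all $v$.

This gives (S1) at light nodes. At a heavy node $v$, Lemma~\ref{lem:supply} with $U=u_a$ says that the last sum in~\eqref{eq:proposal} is at least $[F_v-u_v]_+$. This gives (S1) at $v$. The inequalities of Lemma~\ref{lem:supply} fail with total probability at most $\rho/2$, which proves the first claim.

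For the second claim, if $s>u_i$ then $\P_t(y_i<s)\ge\beta/8$ and we are done. Otherwise let $R=u_i-s$ and $P=\P_t(y_i<s)=\P_t(Z_i>R)$. By Lemma~\ref{lem:load}, it remains to bound the probability that some token loads $i$ along a route that is not $(i,R)$-shallow.

Such routes have $m_\omega\le8\,\E_t[A_\omega\1_{Z_i>R}]$. Condition on the number $\theta$ of a trial that creates a token. Its empty route has $r_\emptyset>\theta+\delta_0$. By~\eqref{eq:grain} and Lemma~\ref{lem:windows}(b), the expected number of its tokens on these routes is at most
\[
\sum_\omega\frac{2^{g(\omega)}m_\omega}{r_\emptyset}\le\frac{64LP}{\theta+\delta_0}.
\]
The average over $\theta$ is $O(L^2)P$. At most $KL$ trials can load $i$.
\end{proof}

\subsection{Movement cost analysis}

Primes again denote values at the previous time. Write $j(\sigma)$ for the class of a route.

\begin{lemma}\label{lem:hidden}
Summing over all routes, $\sum_\sigma2^{j(\sigma)}w(\sigma)V(A_\sigma)=O(L^7)V_T(y)$.
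\end{lemma}
\begin{proof}
Fix $b$ and a time step. Let $\Xi=\sum_{v\in T_b\setminus\{b\}}w_{p(v)}|Z_v-Z'_v|$. For one class $j$, Lemma~\ref{lem:windows}(c) gives
\[
\sum_\sigma w(\sigma)|A_\sigma-A'_\sigma|\le2Lw_{p(b)}|\chi_j-\chi'_j|+O(L^3)\norm{\pi^j-\pi^{j\prime}},
\]
where the last term is present only if $\chi_j,\chi'_j>0$.

In that case couple the walks defining $\pi^j$ and $\pi^{j\prime}$. Let $S_v$ be the sum of $Z^j$ over the children of $v$. The first walk reaches $v$ with probability at most $S_v/Z^j_b$. If both walks reach $v$, they separate there with probability at most $\sum_{p(v')=v}|Z_{v'}-Z'_{v'}|/S_v$, and then end at distance $w_v$. So $\norm{\pi^j-\pi^{j\prime}}\le2\Xi/Z_b$.

Now multiply by $2^j$ and sum over $j$. We have $\sum_j2^j|\chi_j-\chi'_j|=|z_b-z'_b|$, and the classes with $\chi_j>0$ have $\sum2^j\le2Z_b$. The total is at most $2Lw_{p(b)}|z_b-z'_b|+O(L^3)\Xi$.

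Finally, sum over $b$ and over time. Each node lies below at most $L$ light nodes. By~\eqref{eq:levels} and Lemma~\ref{lem:prop}, $V_T(u)=O(L^3)V_T(y)$, and so $V_T(Z)=O(L^3)V_T(y)$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:move}
$V_T(\hat x)=O(L^{12})V_T(y)$.
\end{lemma}
\begin{proof}
Fix the input, a time step and a trial. We bound the change of the trial's contribution to $\hat x-u$ in the norm $\norm\cdot$.

Suppose its class changes, or its token appears or disappears. Let $j$ be the largest class involved. Then $\theta$ lies between the old and new capacity of the empty route of class $j$. This has probability at most $|m_\emptyset-m'_\emptyset|$, and it costs at most $2w(\emptyset)\cdot128\cdot2^j/K$.

Suppose the class stays the same and some grain changes its route. Let $\sigma$ be the longest common prefix of the two routes, and let $e$ be the earlier of the two extensions taken from it. The grain moves a distance of at most $w(e)$. Its number $\theta'$ at $\sigma$ lies between the old and new value of $\min\{1,\sum_{e'\le e}m_{e'}/r_\sigma\}$. These values differ by at most
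\[
\frac1{r_\sigma}\Bigl(\sum_{e'\le e}|m_{e'}-m'_{e'}|+2|m_\sigma-m'_\sigma|\Bigr).
\]
Independently of this $\theta'$, the grain reaches $\sigma$ at the new time with probability at most $m_\sigma\le r_\sigma$. We also have $\sum_{e\ge e'}w(e)\le4Lw(e')$ and $\sum_ew(e)\le4Lw(\sigma)$. So the expected distance moved by the grain within class $j$ is $O(L)\sum_\sigma w(\sigma)|m_\sigma-m'_\sigma|$, summed over the routes of that class.

Summing over grains, trials and times, the expected movement of $\hat x-u$ is
\[
O(L)\sum_\sigma2^{j(\sigma)}w(\sigma)V(m_\sigma)=O(L\cdot L^3\cdot L^7)V_T(y),
\]
by Lemma~\ref{lem:hidden}. Apply~\eqref{eq:norms} and add $V_T(u)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:service} and~\ref{lem:move}, applied to both $y$ and $-y$, Lemma~\ref{lem:repair} yields an $O(L^7)$-dominated algorithm with $V_T(x)=O(L^{14})V_T(y)$. By~\eqref{eq:norms}, its expected movement is $O(L^{15})$ times that of $y$. Appendix~\ref{app:minimax} gives the bound for ultrametrics, and the embedding costs one more factor of $O(L)$.
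\end{proof}

\section{Deterministic metric allocation}\label{sec:det}

\paragraph{A network for the metric.} Given symmetric conductances $g_{ij}\ge0$ with connected support, let $(\cL a)_i=\sum_jg_{ij}(a_i-a_j)$ be the Laplacian and $R$ the matrix of effective resistances. We use two standard facts: $R$ is a metric, and $\cL Rf=-2f$ whenever $\sum_if_i=0$. By~\cite{CDRS93}, the conductances can be chosen so that
\begin{equation}\label{eq:network}
R_{ij}\le d(i,j)\quad\text{for all }i,j,\qquad\sum_{i<j}g_{ij}d(i,j)=n-1.
\end{equation}
To see this, maximize $\ln\mathcal T(g)-\sum_{i<j}g_{ij}d(i,j)$ over $g\ge0$, where $\mathcal T$ is the spanning tree polynomial. The partial derivatives of $\ln\mathcal T$ are the $R_{ij}$. So at the maximum $R_{ij}\le d(i,j)$, with equality if $g_{ij}>0$. Since $\mathcal T$ is homogeneous of degree $n-1$, we have $\sum_{i<j}g_{ij}R_{ij}=n-1$.

\paragraph{Algorithm.} Each point keeps an account that covers its service cost, and it draws resource from its neighbors in proportion to that account. For $a\in\R^M$, put $\Psi(a)=x(0)+\frac12\cL a$. Extend each cost function by $\infty$ below $0$ and by a constant above $1$. Let $a(0)=0$. Call $a$ \emph{sufficient} at time $t$ if
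\[
a_i\ge a_i(t-1)+c_{t,i}(\Psi(a)_i)\qquad\text{for all }i.
\]
The algorithm lets $a(t)$ be the coordinatewise least sufficient vector, and moves to $x(t)=\Psi(a(t))$.

The sufficient vectors form a closed set that is bounded below. It is also closed under coordinatewise minima, because lowering the coordinates other than $i$ can only raise $\Psi(a)_i$. So if it is nonempty, the minimizer of $\sum_ia_i$ is its least element. The vector $x(t)$ sums to $1$ and has finite cost, so it lies in $\Delta$.

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Let $y$ be an offline solution of finite cost, and let $O_t$ be its cost up to time $t$. Define
\[
b(t)=O_t\1+R\bigl(y(0)-y(t)\bigr).
\]
Then $\Psi(b(t))=y(t)$. By~\eqref{eq:network} and the triangle inequality for $R$, each row of $R$ is $1$-Lipschitz with respect to $d$. Hence $|(Rf)_i|\le\norm f$ for vectors $f$ with sum zero. It follows that $b_i(t)-b_i(t-1)$ is at least the offline service cost in step $t$.

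So if $a(t-1)\le b(t-1)$, then $b(t)$ is sufficient, and therefore $a(t)$ exists and $a(t)\le b(t)$. By induction, $a_i(t)\le O_t+\operatorname{diam}(M)$ for all $i$ and $t$.

The service cost paid at $i$ so far is at most $a_i(t)$. Accounts never decrease, and a unit increase of $a_i$ causes movement at most $\frac12\sum_jg_{ij}d(i,j)$. By~\eqref{eq:network}, the total cost is at most
\[
\sum_i\Bigl(1+\frac12\sum_jg_{ij}d(i,j)\Bigr)a_i(t)\le(2n-1)\bigl(O_t+\operatorname{diam}(M)\bigr).\qedhere
\]
\end{proof}

\section{Conclusion}

For non-increasing costs, the competitive ratio of MAP on every metric is linear for deterministic algorithms and polylogarithmic for randomized ones. The main remaining question is whether the randomized ratio is $O(\log^2n)$, as it is for MTS~\cite{BCLL19}. Theorem~\ref{thm:star} shows that non-convexity costs only a constant factor on stars.

Two further questions seem natural. One is to find an efficient algorithm that avoids minimax. The other is whether $k$ indivisible servers with non-increasing costs admit a ratio polylogarithmic in $k$ alone.

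\appendix
\section{From known distributions to worst-case inputs}\label{app:minimax}

Fix the metric and the initial allocation. Suppose that for every distribution as in Section~\ref{sec:prelim}, some online algorithm has expected cost at most $\alpha\,\E\,\OPT$. We show that a single randomized algorithm has expected cost at most $\alpha\,\OPT(I)$ on every finite input $I$.

A randomized algorithm specifies, for each $I$, the law of its trajectory in $\Delta^{|I|}$, consistently under taking prefixes. Conversely, any consistent family of laws defines an algorithm through its conditional distributions. These families form a convex set, which is compact in the product of the weak topologies. The expected cost on $I$ is affine and lower semicontinuous on this set. By compactness, it suffices to handle finitely many inputs $I_1,\dots,I_N$ with finite optimum. Pad them to equal length with zero costs.

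Let $\mathcal U\subseteq\R_+^N$ consist of the vectors that dominate the expected costs of some algorithm on these inputs. It is convex and closed. It is nonempty by the assumption for the uniform distribution. If $(\alpha\,\OPT(I_k))_k\notin\mathcal U$, then a nonnegative linear functional strictly separates this point from $\mathcal U$. Since $\mathcal U\subseteq\R_+^N$, the separation survives a small increase of all coefficients. After normalization, the coefficients form a distribution that contradicts the assumption.

\section{Proof of Corollary~\ref{cor}}

(a) By~\cite{FRT04}, we may lose a factor $O(\log n)$ and assume that $M$ is the leaf set of a $6$-HST, which is an ultrametric. Extend each cost by $\tilde c(s)=\max\{c(\lfloor ks\rfloor),c(\lceil ks\rceil)\}$. This function is unimodal on $[0,1]$. Run the ultrametric algorithm of Theorem~\ref{thm:main} with distances scaled by $k$.

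Attach $k$ new leaves below each point $i$, and fill them in order with total mass $kx_i$, at most $1$ per leaf. This increases movement by a constant factor. We now use the rounding procedure of~\cite{BBMN15}. On a $\sigma$-HST with $\sigma>5$, it follows any online trajectory of leaf masses in $[0,1]$ with total $k$ by a random set of $k$ leaves. The random set has those masses as marginals, and its expected movement is $O(1)$ times that of the trajectory.

The number of servers at $i$ is then $\lfloor kx_i\rfloor$ or $\lceil kx_i\rceil$. So the service cost there is at most $\tilde c_{t,i}(x_i)$. The divisible optimum is at most the integral one, which proves the claim.

(b) Follow the expected allocation of the algorithm of Theorem~\ref{thm:main}. By Jensen's inequality, neither the movement cost nor the service cost increases.

\end{document}
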